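\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\calO{\mathcal{O}}
\def\calM{\mathcal{M}}
\def\BT{\mathcal{B}}
\def\XX{\mathfrak{X}}
\def\ZZ{\mathfrak{Z}}
\def\PGL{{\rm PGL}}
\def\Pic{\mathop{\mathrm{Pic}}\nolimits}
\def\im{\mathop{\mathrm{im}}\nolimits}
\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\sset{\subseteq}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}

\title{Yau's theorem for totally degenerate surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the inequality $c_1^2\leq3c_2$, in every characteristic, for
a surface that degenerates semistably to a union of rational surfaces,
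provided that its Albanese image is not a curve of genus at least two.
If the double curves are rational and the dual complex is thick and
nonpositively curved, then the proviso is unnecessary, and equality
holds exactly for quotients of the Drinfeld upper-half plane.  The
finite field, the building and the local field are all recovered from
the equation $c_1^2=3c_2$.
\end{abstract}

\maketitle

\noindent
A complex surface of general type satisfies $c_1^2\leq3c_2$, and
equality holds just when the surface is uniformized by the ball
\cite{Miy,Yau}.  Mumford \cite{Mum} found a quite different source of
surfaces with $c_1^2=3c_2$: quotients of the Drinfeld upper-half plane
over a local field $F$ by lattices in $\PGL_3(F)$.  The first fake
projective plane arose this way, and Allcock and Kato \cite{AK} showed
that lattices with torsion can be used too.  Mumford's calculation is
equally valid when $F$ has positive characteristic, although the
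inequality is false there \cite{Szp,Eas}.  So one would like to know
whether his surfaces are extremal for some non-Archimedean reason, and
whether being extremal forces a surface to be uniformized.

Our aim is to answer these two questions.
Theorem~\ref{thm-inequality} says that $c_1^2\leq3c_2$ holds in any
characteristic for a surface with a semistable reduction whose
components are rational, or merely have $H^1(\calO)=H^2(\calO)=0$,
unless its Albanese image is a curve of genus${}\geq2$.  It also says
that if a surface with $b_1=0$ violates the inequality, then each of
its semistable reductions has a component with positive geometric
genus.  Theorem~\ref{thm-equality} says that when the dual complex is
thick and nonpositively curved, a totally degenerate surface has
$c_1^2=3c_2$ only if it comes from Mumford's construction.
Corollary~\ref{cor-torsion} extends this to lattices with torsion.

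The closest earlier result is due to Urz\'ua \cite{Urz}; see also
\cite{EFU,Man}.  He observed that for the complement of a line
arrangement, over any field, the logarithmic version of the inequality
is the de~Bruijn--Erd\H{o}s theorem, with finite projective planes as
the extreme case.  Our components are not assumed to have anything to
do with line arrangements, and theorem~\ref{thm-inequality} is not
proven one component at a time.  Over the complex numbers, Calabri,
Ciliberto, Flamini and Miranda \cite{CCFM} bounded $c_1^2$ for certain
degenerations to unions of planes.  In odd characteristic $p$, Langer
\cite{Lan} proved the inequality for surfaces of general type that
lift modulo~$p^2$, and Joshi \cite{Jos} and Terzi \cite{Ter} obtained
other bounds from hypotheses of ordinarity.  We assume no liftability.

The results fall short of a complete analogue of Yau's theorem in two
ways.  When the Albanese image is a curve of genus $g\geq2$, in general
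we get only $c_1^2\leq3c_2+4(g-1)$.  This is sharp for ruled surfaces,
but perhaps not for surfaces of general type.  And we do not know
whether the curvature hypothesis is needed in the case of equality.

\section{Degenerate surfaces}
\label{sec-background}

\noindent
This section fixes notation and collects what we need about semistable
reduction and uniformization.  Throughout, $R$ is a complete discrete
valuation ring with uniformizer $\pi$, fraction field $K$ and
algebraically closed residue field $k$.  The characteristics are
arbitrary.  By $X$ we always mean a smooth, projective, geometrically
connected surface over $K$, and $q(X)=b_1(X)/2$ is the dimension of
its Albanese variety.

A {\it model\/} of $X$ means a regular flat projective $R$-scheme
$\XX$ with generic fiber $X$, whose central fiber is a reduced divisor
with simple normal crossings.  Its dual complex $\Delta$ has a vertex
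$v$ for each component $Y_v$, an edge $e$ for each irreducible double
curve $C_e$, and a triangle for each triple point.  We write $n_1$ and
$n_2$ for the numbers of edges and triangles, $\rho_v$ for the Picard
number of $Y_v$, and $g_e$ for the genus of $C_e$.  The link of $v$ is
the dual graph of the double curves lying in $Y_v$.  If $e$ has ends
$v,w$ and lies in $k_e$ triangles, then we have the triple point
formula
\begin{equation}
\label{eq-triple-point}
(C_e^2)_{Y_v}+(C_e^2)_{Y_w}=-k_e,
\end{equation}
because the central fiber has degree $0$ on $C_e$.

\begin{lemma}
\label{lem-defect}
If $H^2(Y_v,\calO)=0$ for every $v$, then
$$
\tfrac14\bigl(3c_2(X)-c_1^2(X)\bigr)
=\sum_v\bigl(b_2(Y_v)-1\bigr)-n_1+\sum_eg_e-\sum_vq(Y_v).
$$
\end{lemma}

\begin{proof}
By Noether's formula the left side is $c_2(X)-3\chi(\calO_X)$.
Flatness gives
$$
\chi(\calO_X)=\sum_v\chi(\calO_{Y_v})-\sum_e(1-g_e)+n_2.
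$$
The relative logarithmic cotangent sheaf of $\XX$ is locally free, and
restricts on each $Y_v$ to the sheaf of $1$-forms with logarithmic
poles along the double curves.  Summing second Chern classes gives
$$
c_2(X)=\sum_vc_2(Y_v)-4\sum_e(1-g_e)+3n_2.
$$
Since $H^2(Y_v,\calO)=0$, the Picard scheme of $Y_v$ is smooth and
$\chi(\calO_{Y_v})=1-q(Y_v)$.  So
$c_2(Y_v)-3\chi(\calO_{Y_v})=b_2(Y_v)-1-q(Y_v)$, and the lemma follows.
\end{proof}

We will use the standard description of $H^1(X)$ provided by the
weight spectral sequence \cite{RZ,Nak} and \cite[Exp.~IX]{SGA7}.
Namely, the Albanese variety of $X$ has semistable reduction, with
toric part of dimension $b_1(\Delta)$, and with abelian part of the
same dimension as the kernel of
$\prod\Pic^0(Y_v)\to\prod\Pic^0(C_e)$.  In particular,
\begin{equation}
\label{eq-irregularity}
q(X)\geq b_1(\Delta)+\sum_vq(Y_v)-\sum_eg_e.
\end{equation}
If all the $q(Y_v)$ vanish, then $q(X)=b_1(\Delta)$ and the Albanese
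variety is analytically the quotient of $\G_m^{q(X)}$ by a lattice.

We call a model {\it totally degenerate\/} if every $Y_v$ has
$H^1(\calO)=H^2(\calO)=0$ and every $C_e$ is rational.  We call
$\Delta$ {\it thick\/} if it is not a point and every $k_e$ is at
least~$3$.  The relative dualizing sheaf $\omega$ has degree $k_e-2$ on
a rational double curve.  So a totally degenerate model with reducible
central fiber and ample $\omega$ has thick dual complex.  We call
$\Delta$ {\it nonpositively curved\/} if no link contains a cycle of
length less than~$6$, where a double edge counts as a cycle of
length~$2$.  This is the condition for $\Delta$ to be locally CAT(0)
when its triangles are made equilateral \cite[Ch.~II.5]{BH}.

Now let $F$ be a non-Archimedean local field with residue field
$\F_q$.  We write $\BT_F$ for the Bruhat--Tits building of
$\PGL_3(F)$, and $\Omega^2_F$ for the complement of the $F$-rational
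lines in the analytic projective plane.

\begin{prop}[{\rm\cite{Mus}, \cite[\S1]{Mum}}]
\label{prop-Mumford}
Suppose $\Gamma\sset\PGL_3(F)$ is a torsion-free cocompact lattice,
with $N$ orbits on the vertices of $\BT_F$.  Then $\Omega^2_F/\Gamma$
is a smooth projective surface $X_\Gamma$, with ample canonical class
and
$$
c_1^2=3c_2=3N(q-1)^2(q+1).
$$
If\/ $\Gamma$ preserves the types of the vertices, then $X_\Gamma$ has
a projective strictly semistable model over the integers of $F$, with
dual complex $\BT_F/\Gamma$ and with $\omega$ ample.  Each component is
$\P^2$ blown up at all $\F_q$-points, and its double curves are the
exceptional curves and the proper transforms of the $\F_q$-lines.
\qed
\end{prop}

If $F$ is a closed subfield of $K$ containing a uniformizer of $K$,
then base change to $R$ gives a totally degenerate model with thick
nonpositively curved dual complex.  For a cocompact lattice $\Gamma$
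with torsion, $X_\Gamma$ is defined in \cite[\S1]{AK} as
$X_{\Gamma_0}/(\Gamma/\Gamma_0)$, where $\Gamma_0$ is any torsion-free
normal subgroup of finite index.

\section{The inequality}
\label{sec-inequality}

\noindent
Our first result makes no assumption on the dual complex.

\begin{theorem}
\label{thm-inequality}
Suppose $X$ has a model whose components all have $H^2(\calO)=0$.  Then
$c_1^2(X)\leq3c_2(X)+4q(X)$.  If the components also have
$H^1(\calO)=0$, then the following hold.
\begin{itemize}
\item[{\rm(a)}] If the Albanese image of $X$ is not a curve of
genus${}\geq2$, then $c_1^2(X)\leq3c_2(X)$.  Equality implies that the
model is totally degenerate.
\item[{\rm(b)}] If it is a curve of genus $g\geq2$, then
$c_1^2(X)\leq3c_2(X)+4(g-1)$.
\end{itemize}
\end{theorem}

Proposition~\ref{prop-Mumford} shows that (a) is sharp, and the product
of $\P^1$ with a Mumford curve shows that (b) is sharp.

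In view of lemma~\ref{lem-defect}, what we must do is bound the number
of double curves by the Picard numbers of the components.  Write $N_v$
for the space of real divisors on $Y_v$ modulo numerical equivalence,
orient the triangles of $\Delta$, and set
$$
W=\bigoplus_vN_v\ \oplus\ C^2(\Delta,\R).
$$
We give each $N_v$ its intersection form, and the last summand the
positive definite form for which the triangles are orthonormal.  By the
Hodge index theorem,
\begin{equation}
\label{eq-index}
\dim W'\leq\sum_v(\rho_v-1)
\quad\hbox{for every negative semidefinite $W'\sset W$.}
\end{equation}
In a sum over $e\ni v$ we will always orient the edges away from $v$.
Define $\gamma\colon C^1(\Delta,\R)\to W$ by
$$
\gamma(c)=\Bigl(\bigl(\textstyle\sum_{e\ni v}c(e)C_e\bigr)_v\,,\ dc\Bigr),
$$
and write $U$ for its kernel.  We call an element $(D_v)$ of
$\bigoplus N_v$ {\it compatible\/} if $D_v\cdot C_e=D_w\cdot C_e$
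whenever $e$ has ends $v,w$.  This is the same as being orthogonal to
$\im\gamma$.  We fix an ample line bundle on $\XX$, and write $A=(A_v)$
for the compatible class it defines and $\deg C_e$ for its degree on
$C_e$.

\begin{lemma}
\label{lem-isotropic}
The image of $\gamma$ is totally isotropic, and $U$ embeds in
$H^1(\Delta,\R)$.  In particular,
$n_1\leq\sum(\rho_v-1)+b_1(\Delta)$.
\end{lemma}

\begin{proof}
Expand $\sum_v\bigl(\sum_{e\ni v}c(e)C_e\bigr){}^2$.  By
\eqref{eq-triple-point} the square terms add up to
$-\sum_ek_ec(e)^2$, and there is one cross term for each corner of each
triangle.  So a triangle around which $c$ takes the values $x,y,z$
contributes
$$
-x^2-y^2-z^2-2xy-2yz-2zx=-(x+y+z)^2.
$$
This cancels its contribution to the norm of $dc$, so $\gamma(c)^2=0$.

The elements of $U$ are cocycles.  For a function $\phi$ on the
vertices,
\begin{equation}
\label{eq-Laplacian}
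\gamma(d\phi)_v\cdot A_v=\sum_{e\ni v}d\phi(e)\deg C_e
\end{equation}
is the Laplacian of $\phi$ on a connected graph with positive weights.
If $d\phi\in U$ then this vanishes, so $\phi$ is constant.  This proves
the second claim, and the third follows by applying \eqref{eq-index} to
$\im\gamma$.
\end{proof}

\begin{remark}
The map $\gamma$ is a differential in the weight spectral sequence, and
the case $q(X)=0$ of the theorem can also be deduced from the monodromy
theorem of Rapoport and Zink \cite{RZ}.  Summing a local positivity
statement over the links is the method of Garland \cite{Gar}.  The
first step of the next proof is a form of Cartwright's tropical Hodge
index theorem \cite{Car}.
\end{remark}

To remove the term $b_1(\Delta)$ we will enlarge $\im\gamma$ by using
products of elements of $U$.  If cocycles $\alpha,\beta$ take the values
$x,y,z$ and $x',y',z'$ around a triangle $\sigma$, we set
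$(\alpha\wedge\beta)_\sigma=xy'-x'y$.

\begin{lemma}
\label{lem-products}
If $U\neq0$ then $n_1\leq\sum(\rho_v-1)+\dim U-1$.  If the pairing
$\wedge$ is not identically zero on $U$, then $n_1\leq\sum(\rho_v-1)$.
\end{lemma}

\begin{proof}
First we claim that a compatible class $D$ with $D\cdot A=D^2=0$ lies
in $\im\gamma$.  Since the numbers $D_v\cdot A_v$ sum to zero,
\eqref{eq-Laplacian} lets us choose $\phi$ so that
$D'=D-\gamma(d\phi)$ has $D'_v\cdot A_v=0$ for every~$v$.  We still have
$(D')^2=0$, so the Hodge index theorem gives $D'=0$.

For cocycles $\alpha,\beta$ we define
$$
[\alpha\beta]=\bigl(\textstyle\sum_{e\ni v}\alpha(e)\beta(e)C_e\bigr)_v
\in W.
$$
Note that $[\alpha^2]\cdot A>0$ when $\alpha\neq0$.  Suppose
$\alpha\in U$ and that $e$ goes from $v$ to $w$.  For each triangle
$\sigma$ containing $e$, write $y_\sigma$ and $z_\sigma$ for the values
of $\alpha$ on the edges from $v$ and $w$ to the third vertex, so
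$z_\sigma=y_\sigma-\alpha(e)$.  Intersecting the relation
$\gamma(\alpha)_v=0$ with $C_e$ gives
$\alpha(e)(C_e^2)_{Y_v}=-\sum y_\sigma$.  Therefore
\begin{equation}
\label{eq-degree}
[\alpha^2]_v\cdot C_e=\sum_{\sigma\supset e}y_\sigma^2
-\alpha(e)\sum_{\sigma\supset e}y_\sigma
=\sum_{\sigma\supset e}y_\sigma z_\sigma.
\end{equation}
This is symmetric in $v$ and $w$.  So $[\alpha^2]$ is compatible, and by
polarization so is $[\alpha\beta]$ for any $\beta\in U$.

If $\beta$ is any cocycle, then by \eqref{eq-degree} a triangle with
values $x,y,z$ and $x',y',z'$ contributes
$-2(x'^2yz+y'^2zx+z'^2xy)$ to $[\alpha^2]\cdot[\beta^2]$.  Substituting
$z=-x-y$ and $z'=-x'-y'$ turns this into $2(xy'-x'y)^2$.  Thus
\begin{equation}
\label{eq-pairing}
[\alpha^2]\cdot[\beta^2]=2\sum_\sigma(\alpha\wedge\beta)_\sigma^2.
\end{equation}
If $\beta$ also lies in $U$, then \eqref{eq-pairing} shows that
$[(\alpha+t\beta)^2]$ is isotropic for all~$t$.  Looking at the
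coefficient of $t^2$ in its norm, we find
\begin{equation}
\label{eq-negative}
[\alpha\beta]^2=-\sum_\sigma(\alpha\wedge\beta)_\sigma^2.
\end{equation}
So for any fixed nonzero $\alpha\in U$, the span $W'$ of $\im\gamma$ and
all the $[\alpha\beta]$ is negative semidefinite.  Since
$[\alpha^2]\cdot A>0$, it is strictly larger than $\im\gamma$.  Now
\eqref{eq-index} proves the first assertion.

For the second, let $S$ be the set of edges on which some element of
$U$ is nonzero, and choose $\alpha\in U$ to be nonzero on all of them.
It is enough to show that any $\beta\in U$ with $\alpha\wedge\beta=0$ is
a multiple of $\alpha$.  For then \eqref{eq-negative} shows that
$[\alpha\beta]\in\im\gamma$ only when $\beta=0$, so that $\dim W'=n_1$.

Let $\sigma_0$ be a triangle on which $\wedge$ does not vanish.  Its
edges lie in $S$, and there is some $\xi\in U$ with
$(\alpha\wedge\xi)_{\sigma_0}\neq0$.  Consider the equivalence relation
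on $S$ generated by lying in a common triangle, and let $S_0$ be the
class containing the edges of $\sigma_0$.  The ratio
$\beta(e)/\alpha(e)$ is constant on $S_0$.  So after subtracting a
multiple of $\alpha$ we may suppose that $\beta$ vanishes on $S_0$.

Define $\xi_0$ to be $\xi$ on $S_0$ and $0$ elsewhere.  On each triangle
it is either equal to $\xi$ or identically zero, so it is a cocycle.
Formula \eqref{eq-degree} remains true with $\xi_0$ in place of
$\alpha$.  If $e\in S_0$ this is because $\xi_0=\xi$ on all triangles
containing $e$, and if $e\notin S_0$ it is because $\xi_0(e)=0$.  So
$[\xi_0^2]$ is compatible.

By \eqref{eq-pairing}, $[\alpha^2]$ and $[\beta^2]$ are isotropic and
orthogonal.  Our first claim therefore gives
$[\beta^2]-\lambda[\alpha^2]\in\im\gamma$, where
$\lambda=([\beta^2]\cdot A)/([\alpha^2]\cdot A)$.  Hence
$[\beta^2]\cdot[\xi_0^2]=\lambda[\alpha^2]\cdot[\xi_0^2]$.  But
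\eqref{eq-pairing} shows that the left side is zero and that
$[\alpha^2]\cdot[\xi_0^2]>0$.  So $\lambda=0$, and therefore $\beta=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-inequality}]
The first assertion follows from lemmas \ref{lem-defect}
and~\ref{lem-isotropic}, together with \eqref{eq-irregularity} and
$\rho_v\leq b_2(Y_v)$.  Now suppose the components have $H^1(\calO)=0$.
Then $\dim U\leq b_1(\Delta)=q(X)$ and
\begin{equation}
\label{eq-lower-bound}
\tfrac14(3c_2-c_1^2)\geq\Bigl(\sum_v(\rho_v-1)-n_1\Bigr)+\sum_eg_e.
\end{equation}
If the Albanese image is a curve then its genus is $q(X)$.  So (b)
follows from lemma~\ref{lem-products} if $U\neq0$, and from
\eqref{eq-index} applied to $\im\gamma$ if $U=0$.  In the same way, the
parenthesized term in \eqref{eq-lower-bound} is nonnegative if
$q(X)\leq1$, or if $\wedge$ is nonzero on $U$.  In these cases the
conclusions of (a) hold.  So it remains to show that $\wedge$ is nonzero
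on $U$ when the Albanese image is a surface.

The Berkovich space of $X$ deformation-retracts to $\Delta$
\cite{Ber99}.  The Albanese map lifts to a map from its universal cover
to $\G_m^{q(X)}$, given by invertible functions $z_i$ that the deck
transformations multiply by constants.  Near any point of the central
fiber, an invertible function on the generic fiber is a unit times a
monomial in the equations of the components.  So the valuation of $z_i$
factors through the retraction to the universal cover of $\Delta$, where
it is a function $\phi_i$ that is affine on simplices.  The cocycle
$d\phi_i$ descends to $\Delta$.  It lies in $U$ because the divisor of
$z_i$ is principal, hence numerically trivial on each component.  By
Gubler's form of the Bieri--Groves theorem \cite{Gub}, the image of a
$d$-dimensional closed analytic subvariety of $\G_m^n$ under the
valuation map has dimension~$d$.  Therefore the map $(\phi_i)$ has rank
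two on some triangle, and $\wedge$ is nonzero there.
\end{proof}

\section{The central fiber in the case of equality}
\label{sec-central-fiber}

\noindent
The rest of the paper is concerned with the following theorem.

\begin{theorem}
\label{thm-equality}
Suppose $X$ has a totally degenerate model whose dual complex is thick
and nonpositively curved.  Then $c_1^2(X)\leq3c_2(X)$.  Equality holds
if and only if $X\cong X_\Gamma\otimes_FK$, for some local field $F$
that is closed in $K$ and contains a uniformizer of $K$, and some
torsion-free cocompact lattice $\Gamma\sset\PGL_3(F)$.
\end{theorem}

In this section we prove the inequality and identify the components when
equality holds.  The main point is that the Hodge index theorem can
recognize a finite projective plane.  The argument uses an auxiliary
polynomial, in the manner of Delsarte's bounds for codes.

\begin{lemma}
\label{lem-local}
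Let $Y$ be a smooth projective surface over $k$ with $H^1(\calO)=0$ and
Picard number $\rho$.  Let $C_1,\dots,C_d$ be smooth rational curves
forming a nonzero divisor with normal crossings.  Suppose that their dual
graph $G$ has all valences${}\geq3$ and no cycles of length${}<6$.  Then
$\rho-1\geq d/2$.

If equality holds, then $G$ is the incidence graph of a projective plane
of some order $q\geq2$.  Furthermore, there are positive integers $a,b$
with $ab=q$, such that the curves on one side of $G$ have
self-intersection $-a$ and the others have self-intersection $-b$.
\end{lemma}

\begin{proof}
We begin by showing that $a_i:=-C_i^2$ is positive.  Otherwise, blowing
up general points of $C_i$ reduces us to the case $C_i^2=0$.  Then $C_i$
is a fiber of a map to $\P^1$ whose general fiber is $\P^1$, and every
fiber of such a map has a tree as its dual graph.  So the $C_j$ disjoint
from $C_i$ span a forest in $G$.  There are some such $C_j$ because $G$
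has no $3$-cycles.  And each of them meets at most one neighbor of
$C_i$, because there are no $4$-cycles.  So all valences in this finite
forest are at least~$2$, which is absurd.

Let $M$ be the symmetric matrix with $M_{ij}=(a_ia_j)^{-1/2}$ when $i,j$
are adjacent, and all other entries zero.  After rescaling the $C_i$,
their intersection matrix is $M-I$.  Let $m_+$ and $m_-$ be the numbers
of eigenvalues of $M$ that are ${}\geq1$ and ${}<1$.  By the Hodge index
theorem, $m_-\leq\rho-1$ and at most one eigenvalue exceeds~$1$.  So for
the inequality it is enough to show that $m_-\geq m_+$.

Write $\mu$ for the largest eigenvalue.  By the Perron--Frobenius theorem
the others lie in $[-\mu,\mu]$.  Since $G$ has no short odd cycles,
\begin{equation}
\label{eq-traces}
\tr M=\tr M^3=\tr M^5=0.
\end{equation}
Also, $M^2$ is not the identity on any component of $G$, because every
component contains a path of length~$2$.  If $\mu<1$ then $m_+=0<m_-$.
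If $\mu=1$ then $\tr M=0$ and $M^2\neq I$ give $m_+<m_-$.  So we may
suppose $\mu>1$.

By Descartes' rule of signs, a nonzero linear combination of
$x,x^3,x^5$ has at most two positive roots, counted with multiplicity.
So there is a unique such combination $f$ with
$$
f(1)=f(\mu)=1\quad\hbox{and}\quad f'(1)=0.
$$
The same rule shows that $1,1,\mu$ are all the positive roots of $1-f$.
Hence $f\leq1$ on $[0,\mu]$, with equality only at $1$ and $\mu$.  The
even quartic $f'$ vanishes at $1$ and somewhere in $(1,\mu)$, so $f$ is
increasing on $[0,1]$.  As $f$ is odd, it follows that $f\geq-1$ on
$[-\mu,1)$, with equality only at $-1$ and $-\mu$.  Now
\eqref{eq-traces} gives
$$
0=\tr f(M)\geq m_+-m_-,
$$
proving the inequality.

If $\rho-1=d/2$ then $m_+=m_-$, so $\mu>1$ and every eigenvalue is $\pm1$
or $\pm\mu$.  From $\tr M=0$ we see that $-\mu$ occurs exactly once.
Every component of $G$ has an eigenvalue other than $\pm1$, hence has
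$\mu$ as an eigenvalue, so $G$ is connected.  Perron--Frobenius theory
now says that $G$ is bipartite, that $\mu$ has a unit eigenvector $(x_i)$
with positive entries, and that changing its sign on one side gives an
eigenvector for $-\mu$.  Therefore
\begin{equation}
\label{eq-M-squared}
(M^2)_{ij}=\delta_{ij}+2(\mu^2-1)x_ix_j
\quad\hbox{for $i,j$ on the same side.}
\end{equation}
So any two vertices on the same side have a common neighbor, which is
unique since there are no $4$-cycles.  Thus $G$ is the incidence graph of
a projective plane, say of order $q$.

Set $z_i=x_i\sqrt{2(\mu^2-1)a_i}$.  If $i\neq j$ have common neighbor
$l$, then \eqref{eq-M-squared} reads $z_iz_j=1/a_l$.  Since $l$ has at
least three neighbors, $z$ is constant on them.  It follows that $z$ is
constant on each side, and hence so is the self-intersection.  Calling
its two values $-a$ and $-b$, the case $i=j$ of \eqref{eq-M-squared}
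reads $(q+1)/ab=1+1/ab$.  That is, $ab=q$.
\end{proof}

\begin{prop}
\label{prop-components}
Under the hypotheses of theorem~\ref{thm-equality} we have
$c_1^2\leq3c_2$.  If equality holds then $k$ contains a finite field
$\F_q$, and every $Y_v$ is $\P^2_k$ blown up at all $\F_q$-points.  Its
double curves are the exceptional curves and the proper transforms of
the $\F_q$-lines.  Each double curve is exceptional in exactly one of the
two components containing it.
\end{prop}

\begin{proof}
Write $d_v$ for the number of edges at $v$.  By lemma~\ref{lem-defect},
$$
\tfrac14(3c_2-c_1^2)=\sum_v\bigl(b_2(Y_v)-1-d_v/2\bigr),
$$
and by lemma~\ref{lem-local} every term is nonnegative.  Suppose they all
vanish.  Then every link is the incidence graph of a projective plane,
whose order is $k_e-1$ for any edge $e$ at that vertex.  Since $\Delta$
is connected, these planes all have the same order $q$.  By
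\eqref{eq-triple-point}, the negatives of the two self-intersection
numbers of a double curve are divisors of $q$ with sum $q+1$.  So they
are $1$ and $q$.

Thus the double curves of $Y_v$ are $q^2+q+1$ disjoint $(-1)$-curves and
the same number of $(-q)$-curves.  Contracting the former leaves a
surface of Picard number one, on which the latter become smooth rational
curves of self-intersection~$1$.  By adjunction it is a del Pezzo surface
of degree~$9$.  So it is $\P^2_k$ and the curves are lines.  They form a
subplane of order $q$.  Finally, a subplane of $\P^2(k)$ containing the
standard frame is the projective plane over a subfield.
\end{proof}

\section{Uniformization}
\label{sec-uniformization}

\noindent
We now assume equality in theorem~\ref{thm-equality} and construct $F$
and $\Gamma$.  At this stage the universal cover $B$ of $\Delta$ could
be an exotic building.  We will rule this out by producing the linear
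forms of the Drinfeld plane, as sections of line bundles.

Let $\Gamma=\pi_1(\Delta)$, and let $\ZZ$ be the corresponding cover of
the formal completion of $\XX$.  Its central fiber $\ZZ_0$ has dual
complex $B$.  From now on $u,v,w$ are vertices of $B$, and $Y_u$ and
$C_{uw}$ are components and double curves of $\ZZ_0$.  We call a neighbor
$w$ of $u$ a {\it point\/} or a {\it line\/} at $u$, according to whether
$C_{uw}$ is exceptional in $Y_u$ or not.  We use the letters $P$ and $L$
for these neighbors and also for their curves.  Writing $H$ for the class
of a general line, on each component we have
\begin{equation}
\label{eq-omega}
\omega+3H=\sum L+2\sum P.
\end{equation}

At each corner of a triangle, one edge leads to a point and the other to
a line.  So the vertices of $B$ can be given types in $\Z/3$, with the
type increasing by $1$ from a vertex to a line.  Since $B$ is simply
connected and its links are generalized triangles, it is a thick building
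of type $\tilde A_2$ \cite{Tits}.  We refer to \cite{AB} for the standard
facts about buildings used below.

Given $v$ and $u$, choose an apartment containing both.  Identify its
vertices with $\Z^3/\Z(1,1,1)$ so that $v$ is the origin, the steps $e_i$
lead to lines, the steps $-e_i$ lead to points, and $u=(x_1,x_2,x_3)$
with $x_1\geq x_2\geq x_3$.  The numbers $m=x_1-x_2$ and $n=x_2-x_3$ do
not depend on these choices.  We set
\begin{align*}
h_v(u)&=m+2n=x_1+x_2+x_3-3\min x_i,\\
h'_v(u)&=2m+n=3\max x_i-x_1-x_2-x_3.
\end{align*}
Exchanging $u$ and $v$ exchanges $m$ and $n$, so $h'_v(u)=h_u(v)$.

Let $P_0=u-e_1$ and $L_0=u+e_3$.  The chamber $\{u,P_0,L_0\}$ is the
projection to $u$ of the chamber $\{0,-e_1,e_3\}$.  Consider the
retraction of $B$ onto our apartment, centered at the latter chamber.  It
preserves $h_v$ and $h'_v$.  It sends the points of $L_0$ other than
$P_0$ to $u-e_2$, and the points off $L_0$ to $u-e_3$.  It sends the
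lines through $P_0$ other than $L_0$ to $u+e_2$, and the lines missing
$P_0$ to $u+e_1$.  From this one reads off the following, for the
neighbors $w$ of $u$.
\begin{itemize}
\item[(i)] $h_v(w)-h_v(u)$ is $1$ for lines and $2$ for points, except
that it is smaller by $3$ in these cases: $w=P_0$, if $n=0<m$; and $w$ is
$L_0$ or a point of $L_0$, if $n>0$.
\item[(ii)] $h'_v(w)-h'_v(u)$ is $2$ for lines and $1$ for points, except
that it is smaller by $3$ in these cases: $w=L_0$, if $m=0<n$; and $w$ is
$P_0$ or a line through $P_0$, if $m>0$.
\end{itemize}

\begin{lemma}
\label{lem-Pic}
We have $H^0(\ZZ,\calO)=R$.  Restriction identifies $\Pic\ZZ$ with the
group of elements of $\prod\Pic Y_u$ whose degrees agree on every double
curve.  In particular $\Pic\ZZ$ is torsion-free.
\end{lemma}

\begin{proof}
Resolve $\calO_{\ZZ_0}$ by the structure sheaves of the components,
double curves and triple points.  These have no higher cohomology, so
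$H^i(\ZZ_0,\calO)=H^i(B,k)$.  Since $B$ is contractible, this is $k$ for
$i=0$ and vanishes otherwise.  It follows that $H^0(\ZZ,\calO)=R$ and
that line bundles lift uniquely from $\ZZ_0$ to $\ZZ$.  The analogous
resolution of $\calO^\times_{\ZZ_0}$, with the vanishing of
$H^1(B,k^\times)$ and $H^2(B,k^\times)$, identifies $\Pic\ZZ_0$ with the
kernel of $\prod\Pic Y_u\to\prod\Pic C_{uw}$.
\end{proof}

Since $L_0+\sum_{P\in L_0}P$ has class $H$, (i) and \eqref{eq-omega} show
that the restriction of $\omega^{-1}\bigl(\sum_wh_v(w)Y_w\bigr)$ to $Y_u$
is three times the class
\begin{equation}
\label{eq-classes}
H\ \hbox{ if $u=v$},\qquad
H-P_0\ \hbox{ if $n=0<m$},\qquad
0\ \hbox{ if $n>0$}.
\end{equation}
So these classes have matching degrees on the double curves.  By
lemma~\ref{lem-Pic} they define a line bundle $\calM_v$ on $\ZZ$, with
\begin{equation}
\label{eq-cube}
\calM_v^{\otimes3}\cong\omega^{-1}\bigl(\textstyle\sum_wh_v(w)Y_w\bigr).
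\end{equation}
We write $\Lambda_v$ for $H^0(\ZZ,\calM_v)$.

\begin{lemma}
\label{lem-sections}
$\Lambda_v$ is a free $R$-module of rank~$3$ that generates $\calM_v$.
Restriction to $Y_v$ identifies $\Lambda_v/\pi\Lambda_v$ with the space
$H^0(Y_v,H)$ of linear forms.
\end{lemma}

\begin{proof}
We build up $\ZZ_0$ from $Y_v$ by adjoining one component at a time, in
order of increasing $h'_v$.  By (ii), a new component $Y_u$ meets the
earlier ones in the curve $S$, where $S=L_0$ if $m=0$, and otherwise $S$
is the union of $P_0$ and the lines through it.  In either case $S$ is a
tree of smooth rational curves.  By \eqref{eq-classes}, either $\calM_v$
is trivial on $Y_u$, or else $m>0$ and it is the pencil $H-P_0$.  The
pencil has degree $1$ on $P_0$ and degree $0$ on the rest of $S$.  In
both cases
$$
H^i(Y_u,\calM_v)\to H^i(S,\calM_v)
$$
is an isomorphism for all $i$, and sections that generate $\calM_v$ on
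$S$ generate it on $Y_u$.  By Mayer--Vietoris and induction, $\calM_v$ is
globally generated on each of our finite unions, and its cohomology there
restricts isomorphically to its cohomology on $Y_v$.

The same then holds for $\ZZ_0$.  Indeed, its cohomology is computed by
the complex of sections over the components, double curves and triple
points.  This is the inverse limit of the corresponding complexes for the
finite unions, whose transition maps are surjective quasi-isomorphisms.
In particular $H^1(\ZZ_0,\calM_v)=0$, so sections lift from $\ZZ_0$ to
$\ZZ$, and the lemma follows by flatness.
\end{proof}

\begin{lemma}
\label{lem-neighbors}
The spaces $\Lambda_v\otimes K$ are canonically identified with each
other, up to scalars.  If $w$ is a neighbor of $v$, then $\Lambda_w$ is
homothetic to the set of $s\in\Lambda_v$ that vanish on $Y_w$.  These are
the $s$ whose reductions vanish on the point or line $w$ of $\P^2_k$.
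\end{lemma}

\begin{proof}
Suppose $w$ is a neighbor of $v$.  We have
$h_w(u)-h_v(u)=h'_u(w)-h'_u(v)$.  By (ii), this function of $u$ takes only
two values, differing by~$3$.  It is positive at $v$ and negative at $w$.
So \eqref{eq-cube} and lemma~\ref{lem-Pic} give
$\calM_w\cong\calM_v(-D)$, where $D$ is a reduced union of components
that includes $Y_w$.  Hence $\pi\Lambda_v\sset\Lambda_w\sset\Lambda_v$.

For arbitrary $v$ and $w$ it follows that $h_w-h_v$ is bounded and is
constant modulo~$3$.  It expresses $\calM_w$ as the twist of $\calM_v$ by
a bounded combination of components, well-defined up to multiples of
$\ZZ_0$.  Isomorphisms of line bundles on $\ZZ$ are unique up to
$R^\times$, so this proves the first claim.

Returning to neighbors, the elements of $\Lambda_w$ vanish on $Y_w$ as
sections of $\calM_v$.  Conversely, suppose $s\in\Lambda_v$ vanishes on
$Y_w$.  Then $\pi s$ lies in $\Lambda_w$, and vanishes on $Y_w$ even as a
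section of $\calM_w$.  Lemma~\ref{lem-sections} gives
$\pi s\in\pi\Lambda_w$, so $s\in\Lambda_w$.  Finally, on $Y_w$ the bundle
$\calM_v$ is either trivial or the pencil $H-P_0$ with $P_0=C_{vw}$.  So a
section vanishes on $Y_w$ just if it vanishes on $C_{vw}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-equality}]
By propositions \ref{prop-Mumford} and~\ref{prop-components}, all that
remains is to uniformize $X$ in the case of equality.  Write $V$ for the
common space $\Lambda_v\otimes K$.  By the naturality of our
constructions, $\Gamma$ acts projectively on $V$, and
$v\mapsto\Lambda_v$ is an equivariant map $\iota$ from $B$ to the building
$\BT_K$ of lattices in $V$.

By lemma~\ref{lem-neighbors}, $\iota$ is simplicial and embeds each link
as the incidence graph of a subplane.  In the angular metrics, the
smaller graph has diameter $180^\circ$ and the larger has girth
$360^\circ$.  So this embedding of links is isometric.  Therefore $\iota$
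is locally an isometric embedding, hence globally one because both spaces
are CAT(0) \cite[II.4.14]{BH}.

It follows that the building at infinity of $B$, which is a thick
projective plane, is a subplane of $\P(V)$.  After choosing a basis of $V$
we may identify it with $\P^2(F)$ for some subfield $F$ of $K$.  As
$\Gamma$ preserves this subplane, it acts through $\PGL_3(F)$.  The image
$\iota(B)$ is the union of the apartments determined by the bases of
$F^3$.  The rays from a vertex $v$ to the points of $\P^2(F)$ lie in
$\iota(B)$, and every line at $v$ begins such a ray.  So the reduction of
$\P^2(F)$ in $\P(\Lambda_v/\pi\Lambda_v)$ is exactly the set of
$\F_q$-rational linear forms.

Applying this to the lattice $R^3$ shows that $F$ has residue field
$\F_q$.  Applying it to $R\oplus R\oplus\pi R$ shows that $F$ contains a
uniformizer of $K$, for otherwise the reduction would lie in the union of
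a line and a point.  Now we replace $F$ by its closure, which is a local
field and has the same reductions.  Then $\iota(B)$ is $\BT_F$.  Since
$\Gamma$ acts freely and cocompactly on $B$, it is a torsion-free
cocompact lattice in $\PGL_3(F)$.

By lemma~\ref{lem-sections}, $V$ defines a $\Gamma$-equivariant map from
the generic fiber of $\ZZ$ to $\P^2_K$.  We claim that its image misses
every $F$-rational line.  Given a nonzero $s\in F^3$ and a vertex $v$,
scale $s$ to lie in $\Lambda_v$ but not $\pi\Lambda_v$.  Its restriction
to $Y_v$ is an $\F_q$-rational linear form, so has divisor
$L+\sum_{P\in L}P$ for some line $L$.  By lemma~\ref{lem-neighbors}, $s$
vanishes on each component that meets $Y_v$ along one of these curves.
After dividing by the equations of those components we are left with a
section that has no zeros on $Y_v$.  So $s$ has no zeros in the generic
fiber that specialize to $Y_v$.  As $v$ was arbitrary, this proves the
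claim.

Passing to the quotient by $\Gamma$ and using GAGA, we get a morphism
$\phi\colon X\to X':=X_\Gamma\otimes_FK$.  It is generically \'etale,
because the map $\ZZ\to\P^2_R$ defined by $\Lambda_v$ is \'etale at a
general point of $Y_v$.  So $K_X=\phi^*K_{X'}+D$ with $D$ effective.  The
components of the central fiber of $\XX$ are the same as in
proposition~\ref{prop-Mumford}, and there is one for each $\Gamma$-orbit
of vertices of $\BT_F$.  Therefore $K_X$ is ample and $K_X^2=K_{X'}^2$.
On the other hand,
$$
K_X^2=(\deg\phi)\,K_{X'}^2+\phi^*K_{X'}\cdot D+K_X\cdot D.
$$
This forces $\deg\phi=1$ and $D=0$.  So $\phi$ is \'etale of degree one,
which is to say an isomorphism.
\end{proof}

Passing to finite covers brings in the surfaces whose natural integral
models are not models in our strict sense.  These include Mumford's fake
plane and the one in \cite{AK}.

\begin{cor}
\label{cor-torsion}
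The following are equivalent.
\begin{itemize}
\item[{\rm(a)}] $c_1^2(X)=3c_2(X)$, and some geometrically connected
finite \'etale Galois cover of $X$ has a totally degenerate model whose
dual complex is thick and nonpositively curved.
\item[{\rm(b)}] $X\cong X_\Gamma\otimes_FK$, where $F$ is as in
theorem~\ref{thm-equality} and $\Gamma\sset\PGL_3(F)$ is a cocompact
lattice, possibly with torsion, that acts freely on the geometric points
of $\Omega^2_F$.
\end{itemize}
\end{cor}

\begin{proof}
Given (b), choose a torsion-free normal subgroup of finite index in
$\Gamma$ that preserves types, and apply proposition~\ref{prop-Mumford}.
Such a subgroup exists because $\Gamma$ is residually finite and has only
finitely many conjugacy classes of torsion elements.

Given (a), the cover also has $c_1^2=3c_2$, so by
theorem~\ref{thm-equality} it is $X_{\Gamma_0}\otimes_FK$ for some
torsion-free $\Gamma_0$.  The universal cover of its Berkovich space is
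$\Omega^2_F\otimes_FK$.  So the lifts of the elements of the Galois group
form a group $\Gamma$ of $K$-analytic automorphisms of
$\Omega^2_F\otimes_FK$, in which $\Gamma_0$ has finite index.  Berkovich
\cite{Ber95} proved that every such automorphism lies in $\PGL_3(F)$.  So
$\Gamma$ is a lattice and $X\cong X_\Gamma\otimes_FK$.  It acts freely
because the cover is \'etale.
\end{proof}

\frenchspacing
\end{document}
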